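\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dff}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\cont}{Cont}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\ptn}{par}
\DeclareMathOperator{\id}{id}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\g}{\mathfrak g}
\newcommand{\cc}{\mathfrak c}
\newcommand{\BG}{B\overline{\Gamma}}
\newcommand{\e}{\varepsilon}

\title[Contact foliations]{The Haefliger--Thurston conjecture fails for contact foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
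Haefliger and Thurston conjectured that the classifying space of framed foliations of codimension $m$ is $2m$-connected. For foliations with a transverse contact structure, $m=2n+1$, the perfectness of the contactomorphism group gives $(m+1)$-connectedness. We show that the contact version of the conjecture is false. For all large $n\equiv 2,3 \pmod 4$ the classifying space has an uncountable homotopy group in a degree at most $2m$, and the contactomorphism group of every closed contact $m$-manifold has uncountable homology in a degree at most $m$. The cause is a superexponential amount of Gelfand--Fuks cohomology below the degree of the Godbillon--Vey class.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\alpha)$ be a contact manifold of dimension $m=2n+1\ge3$, and let $\cont_c(M,\alpha)_0$ be the identity component of its group of compactly supported $C^\infty$ contactomorphisms. Rybicki \cite{Ry} proved that the first homology of this group, taken as a discrete group, vanishes. He then raised the question of the connectivity of the classifying space of contact foliations, which governs the higher homology.

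Let $\Gamma$ be the groupoid of germs of coorientation preserving contactomorphisms of $\R^m$. The normal bundle defines a map $B\Gamma\to BU(n)$. Its homotopy fiber $\BG$ classifies framed Haefliger structures with a transverse contact structure. McDuff \cite{McD} showed that $\BG$ is $m$-connected. Nariman \cite{Na} proved a Mather--Thurston theorem for contactomorphisms and deduced from Rybicki's theorem that $\BG$ is $(m+1)$-connected. To our knowledge this is the best result so far.

For the groupoid of all diffeomorphisms Haefliger and Thurston conjectured $2m$-connectedness (see \cite{Th} and the survey \cite{Na2}). The secondary classes given by Bott's vanishing theorem begin in degree $2m+1$, and they do so in the contact case too. Thus the contact version of the conjecture states that $\BG$ is $2m$-connected. Our main result disproves it.

\begin{thm}\label{main}
For every sufficiently large $n\equiv2,3\pmod 4$ there is a degree $i$, with $2n+3\le i\le 4n+2$, such that $\pi_i(\BG)\otimes\Q$ is uncountable. In particular, $\BG$ is not $2m$-connected.
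\end{thm}

\begin{cor}\label{groups}
For such $n$, let $(M,\alpha)$ be a closed connected contact manifold of dimension $2n+1$, or the standard $\R^{2n+1}$. Then the homology group $H_q(\cont_c(M,\alpha)_0;\Q)$ of the discrete group is uncountable for some $q$ with $2\le q\le 2n+1$.
\end{cor}

The proof has two independent parts. The first concerns the continuous cohomology of the Lie algebra $K=K_n$ of formal contact vector fields.

\begin{thm}\label{lie}
For all sufficiently large $n$ one has
\[\sum_{i\le 4n+3}\dim H^i(K_n)\ge \frac{n!}{13^n}.\]
If moreover $n\equiv2,3\pmod4$, the same bound holds for the sum over $i\le 4n+2$.
\end{thm}

Earlier results on $H^*(K_n)$ include its finite dimensionality and computations in a stable range (\cite{GS}, \cite{Ro}). By analogy with the algebra of all formal vector fields \cite{Fu}, one might expect it to be the cohomology of the Weil algebra of $\mathfrak{sp}(2n)\oplus\R$, truncated above polynomial degree $2n+1$. We recall this description being attributed to Feigin in \cite{Fu}, but we have not been able to check the source. It is incompatible with Theorem \ref{lie}. The Euler characteristic computed below agrees with it for $n\le2$ and differs from it for $n=3$ (section 10).

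A Lie algebra class need not a priori be nonzero on any foliation, and we have no explicit foliations on which to evaluate the new classes. The second part of the proof does without examples.

\begin{thm}\label{real}
Let $n$ be arbitrary and $k\ge1$. Suppose that $H_j(\BG;\Q)$ is countable for all $j<k$. Then the characteristic class defined by any nonzero element of $H^k(K)$ takes uncountably many values on $H_k(\BG;\Q)$.
\end{thm}

Theorem \ref{lie} follows from an exact formula for an Euler characteristic (sections 3 and 4). It is a Gaussian integral, which we factor into Gamma functions by the change of variables that Getzler and Kapranov \cite{GK} and Borinsky \cite{Bo} use for graph complexes; see also \cite{WZ}.

For Theorem \ref{real} we observe that a characteristic cocycle with countably many periods is the coboundary of a measurable cochain, up to a term with countably many values. We make this cochain bounded (section 7) and then differentiate it (section 8). For locally compact groups this is the circle of ideas of van Est and of Austin and Moore \cite{AM}, and it depends on Haar measure. Our substitute is a probability measure on analytic contactomorphisms that is differentiable along all contact vector fields with a larger domain of analyticity. We construct it in section 6 by an iteration of Kolmogorov's type. Quasi-invariant measures on diffeomorphism groups were constructed earlier, in a different way, by Shavgulidze \cite{Sh}.

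\section{Characteristic classes of contact foliations}

On $\R^m$ we use the form $\alpha=dz+\frac12\sum(x_i\,dy_i-y_i\,dx_i)$, and we identify a contact vector field $X$ with its Hamiltonian $\alpha(X)$. Then $K=\R[[z,x,y]]$. Let $\g\subset K$ be the subalgebra of polynomials. Give $z$ degree $2$ and $x_i,y_i$ degree $1$, and let $\g^{(w)}$ be spanned by the monomials of degree $w+2$. This is a grading of the Lie algebra $\g$, and we call $w$ the \emph{weight}. The subalgebra $\cc=\g^{(0)}$ is the sum of $\mathfrak{sp}(2n)$ and the line spanned by the grading element. If $V$ is the standard representation of $\Sp(2n)$, then
\begin{equation}\label{grading}
\g^{(w)}\cong\bigoplus_{2a+b=w+2}S^bV .
\end{equation}
The complex $C^*(K)$ consists of the alternating forms that depend on finite jets. It is the graded dual of the chain complex $\Lambda^*\g$, whose components of given degree and weight are finite dimensional. Hence a cocycle is exact if it vanishes on all cycles of $\Lambda^*\g$.

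Fix a cocycle $\omega\in C^k(K)$. Let $P$ be the manifold of $r$-jets at $0$ of elements of $\Gamma$ with source $0$, and let $o\in P$ be the jet of the identity. Contactomorphisms and contact vector fields prolong to $P$. For large $r$ there is a closed $\Gamma$-invariant form $\Omega$ on $P$ with $\Omega_o(X_1,\dots,X_k)=\omega(X_1,\dots,X_k)$, see \cite{BH}. The projection $P\to\R^m$ is a principal bundle whose structure group $J$ retracts onto $U(n)$. Therefore $\BG$ is the classifying space of the \'etale groupoid $\Gamma\ltimes P$. We use the following model for it.

\begin{thm}[Moerdijk \cite{Mo}, extending Segal \cite{Se}]
Let an \'etale groupoid over a manifold be given, together with a basis of contractible open sets. Form the discrete category whose objects are the sets of the basis, and whose arrows $W'\to W$ are the continuous sections of the source map over $W'$ for which the target map embeds $W'$ in $W$. Then the nerve of this category is weakly equivalent to the classifying space of the groupoid.
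\end{thm}

Write $P=\R^m\times J$ and take a countable basis of sets $W=U\times O$, where $U$ is a ball and $O$ is a coordinate ball. Each $W$ is convex in its coordinates and has a center. An arrow $U'\times O'\to W$ is a contact local diffeomorphism $U'\to\R^m$ whose prolongation embeds $U'\times O'$ in $W$. These maps form a Borel subset of the Polish space $C^\infty(U',\R^m)$. So the set $\mathcal N_j$ of $j$-simplices
\[\sigma=\big(W_0\xleftarrow{f_1}W_1\leftarrow\cdots\xleftarrow{f_j}W_j\big)\]
of the nerve is a standard Borel space, and the face maps are Borel. The complex $C_j=\Q[\mathcal N_j]$ computes $H_*(\BG;\Q)$.

Define a singular simplex $\Delta(\sigma)$ in $W_0$ by induction. For $j=0$ it is the center of $W_0$. For $j>0$ it is the straight cone from this center over $f_1\Delta(f_2,\dots,f_j)$. Put
\begin{equation}\label{cocycle}
c(\sigma)=\int_{\Delta(\sigma)}\Omega,\qquad \sigma\in\mathcal N_k .
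\end{equation}
By Stokes' theorem and the invariance of $\Omega$, the Borel function $c$ is a cocycle. Its class is the \emph{characteristic class} defined by $\omega$.

\section{An Euler characteristic}

Put $N=n+1$. The relative complex $C^*(K,\cc)$ consists of the $\Sp(2n)$-invariants of weight zero in the exterior algebra on $\bigoplus_{w\ne0}(\g^{(w)})^*$. A monomial contains at most $2n+1$ factors with $w<0$, and their weights add up to at least $-2N$. So a monomial of weight zero has at most $2N$ factors with $w>0$. Thus the complex is finite dimensional and
\begin{equation}\label{top}
C^i(K,\cc)=0\quad\text{for } i>4n+3 .
\end{equation}
Let $\chi_n$ be its Euler characteristic. It is the constant term in $t$ of
\[\int(1-t^{-2})\det(1-t^{-1}g|V)\prod_{w\ge1}\det(1-t^wg|\g^{(w)})\,dg,\]
where we integrate over the compact symplectic group. The first two factors equal $-t^{-2N}(1-t^2)\det(1-tg|V)$. Hence
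\begin{equation}\label{chi}
\chi_n=-[t^{2N}]\int F\,dg,
\end{equation}
where $F=\sum_j(-1)^j\Lambda^jT$ is formed from the graded character
\[T=t^2+th_1+\sum_{2a+b\ge3}t^{2a+b-2}h_b,\qquad h_b=S^bV .\]

We regard $T$ and $F$ as power series in $t$ over the ring of symmetric functions $\Q[p_1,p_2,\dots]$. Then they do not depend on $n$, and
\[F=\exp\Big(-\sum_{k\ge1}\frac{\psi_kT}{k}\Big),\qquad \psi_k(t)=t^k,\quad \psi_k(p_j)=p_{jk}.\]
Let $\E$ be the linear functional on symmetric functions that takes the value $1$ on a Schur function $s_\lambda$ if all columns of $\lambda$ have even length, and $0$ otherwise. It is classical that $\int s_\lambda\,dg=\E(s_\lambda)$ if $\lambda$ has at most $2n$ rows. For other $\lambda$ the integral is $0$, since $S_\lambda V=0$. Only even powers of $t$ occur in $\E(F)$. With $s=t^2$ we write
\[\E(F)=\gamma(s)=\sum_{N\ge0}\gamma_Ns^N .\]
Let $\ptn(j)$ be the number of partitions of $j$.

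\begin{lem}\label{unstable}
One has $\displaystyle\chi_n=\sum_{j=0}^N(2N-2j+1)\ptn(j)-\gamma_N$.
\end{lem}

\begin{proof}
Write $T=\sum_{w\ge1}t^wT_w$. Each $T_w$ is a sum of symmetric powers of $V$. The coefficient of $t^{2N}$ in $F$ is the sum of the terms $(-1)^{\sum e_w}\bigotimes\Lambda^{e_w}T_w$ with $\sum we_w=2N$. By Pieri's rule such a term involves only diagrams with at most $\sum e_w\le2N$ rows. The integral differs from $\E$ only on diagrams with even columns and more than $2n$ rows, hence at least $2N$ rows. These occur only in $\Lambda^{2N}T_1$, which has positive sign. By \eqref{chi} we get $\chi_n=P_N-\gamma_N$. Here $P_N\ge0$ counts the constituents of
\[\Lambda^{2N}T_1=\Lambda^{2N}(h_3+2h_1)\]
that have even columns and exactly $2N$ rows.

By Cauchy's formula the multiplicity space of $s_\lambda$ in $h_{b_1}\cdots h_{b_{2N}}$ is the weight space $(b_1,\dots,b_{2N})$ of $S_\lambda\R^{2N}$, compatibly with permutations of the factors. If $\lambda$ has $2N$ rows and $\lambda^-$ is obtained by deleting its first column, then $S_\lambda\R^{2N}=\det\otimes S_{\lambda^-}\R^{2N}$. So the multiplicity of $s_\lambda$ in $\Lambda^{2N}(h_3+2h_1)$ equals that of $s_{\lambda^-}$ in $S^{2N}(h_2+2)$. It follows that $P_N$ is the dimension of the space of $\Sp(2N)$-invariants in $S^{2N}(\mathfrak{sp}(2N)\oplus\R^2)$. For $j\le N$ the algebra $\mathfrak{sp}(2N)$ has $\ptn(j)$ independent invariants of degree $2j$, and it has none of odd degree.
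\end{proof}

We will need one coefficient. The coefficient of $t^2$ in $F$ is
\[\Lambda^2(h_3+2h_1)-(2+h_2+h_4),\]
and therefore
\begin{equation}\label{gone}
\gamma_1=4-2=2 .
\end{equation}

To compute $\gamma$, let $\iota_k=1$ for even $k$ and $\iota_k=0$ for odd $k$. With the M\"obius function $\mu$ put
\[A_1=1-s,\qquad A_k=\sum_{j\mid k}\mu(j)s^{k-k/j}\quad(k\ge2),\qquad a_k=\frac{A_k}{ks^k},\]
\[\ell_k=\frac{1-A_k+A_k\log A_k+A_k\log(1-s^k)+s^k-s^{2k}}{ks^k}-\frac{\log A_k}2-\frac{\iota_k}{2k}.\]
Finally let
\[\St(x)=\sum_{j\ge1}\frac{B_{2j}}{2j(2j-1)}x^{2j-1}\]
be Stirling's series.

\begin{prop}\label{product}
In $\Q[[s]]$ one has
\[\log\gamma(s)=\sum_{k\ge1}\big(\St(1/a_k)+\ell_k\big),\]
and the $k$-th summand vanishes to order at least $k/6$.
\end{prop}

\begin{proof}
Littlewood's identity (\cite{Mac}, I.5) says that the sum of the $s_\lambda$ with even columns is $\exp\sum_k(p_k^2-p_{2k})/2k$. Pairing with this sum in the Hall scalar product gives
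\[\E\exp\Big(\sum_k\frac{c_kp_k}k\Big)=\exp\sum_k\Big(\frac{c_k^2}{2k}-\frac{\iota_kc_k}k\Big).\]
Thus $\E$ is the expectation for independent Gaussian variables $p_k$ with densities proportional to $e^{-Q_k}$, where
\[Q_k(x)=\frac{x^2}{2k}+\frac{\iota_kx}k .\]
Note that $Q(p):=\sum_kQ_k(p_k)$ equals $\sum_k\psi_k(h_2)/k$.

Introduce the variables $q_k=\sum_{j\ge1}t^{(j-1)k}p_{jk}/j$. Then
\[\psi_k\Big(\sum_bt^bh_b\Big)=e^{t^kq_k},\qquad t^kp_k=\sum_j\frac{\mu(j)}jt^{jk}q_{jk}.\]
The second formula gives $\sum_k(t^{-k}-t^k)p_k/k=\sum_ka_kt^kq_k$. Also
\[T+h_2=\frac{\sum_bt^bh_b}{s(1-s)}-s^{-1}-1+s-(t^{-1}-t)p_1 .\]
Hence, comparing the coefficients of each monomial in the $p_j$, we obtain
\[\sum_k\frac{\psi_kT}k+Q(p)=\sum_k\Phi_k(q_k),\]
where
\[\Phi_k(x)=\frac1k\Big(\frac{e^{t^kx}}{s^k(1-s^k)}-s^{-k}-1+s^k\Big)-a_kt^kx .\]
We have $ka_kt^k=t^{-k}-\iota_k+O(t^{k/3})$, and so $\Phi_k=Q_k+O(t^{k/3})$ in $\Q[x][[t]]$. Therefore
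\[F=e^{Q(p)-Q(q)}\prod_ke^{Q_k(q_k)-\Phi_k(q_k)},\]
and everything on the right converges $t$-adically.

For every series $f$ one has $\E\big(e^{Q(p)-Q(q)}f(q)\big)=\E f(p)$. Indeed, modulo a given power of $t$ the substitution $p\mapsto q$ is a finite composition of shears $p_k\mapsto p_k+h$, where $h=O(t)$ does not involve $p_k$. For one shear the identity is the translation invariance of Lebesgue measure, expanded in powers of $h$. By independence we conclude that
\[\gamma=\prod_kI_k,\qquad I_k=\E\,e^{Q_k(p_k)-\Phi_k(p_k)}=1+O(t^{k/3}).\]

For small real $t>0$ the function $\Phi_k$ is convex and is at least $|x|-C_k$. So we may expand under the integral sign, and $I_k$ is the asymptotic expansion, as $t\to0^+$, of $\int e^{-\Phi_k}dx\big/\int e^{-Q_k}dx$. The denominator is $\sqrt{2\pi k}\,e^{\iota_k/2k}$. The substitution $v=e^{t^kx}/(ks^k(1-s^k))$ shows that the numerator is
\[t^{-k}\,e^{(s^{-k}+1-s^k)/k}\,\big(ks^k(1-s^k)\big)^{a_k}\int_0^\infty v^{a_k-1}e^{-v}\,dv .\]
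By Stirling's formula the logarithm of the last integral has the expansion
\[(a_k-\tfrac12)\log a_k-a_k+\tfrac12\log2\pi+\St(1/a_k).\]
Collecting terms we get $\log I_k=\St(1/a_k)+\ell_k$.
\end{proof}

\section{Proof of Theorem \ref{lie}}

Put $w_N=(N-1)!/(2\pi)^N$. The coefficient $\sigma_N$ of $s^N$ in $\St(s)$ vanishes for even $N$. For odd $N$ it equals $(-1)^{(N-1)/2}\zeta(N+1)w_N/\pi$.

\begin{lem}\label{asy}
As $N\to\infty$, one has $\gamma_N\sim\sigma_N$ for odd $N$ and $\gamma_N\sim2\sigma_{N-1}$ for even $N$.
\end{lem}

\begin{proof}
Write $\log\gamma=\sum l_Ns^N$. We claim that
\begin{equation}\label{lN}
l_N=\sigma_N+O\big(N^24^N\lfloor N/2\rfloor!\big).
\end{equation}
The polynomial $A_k-1$ has coefficients $0,\pm1$ and vanishes to order at least $k/2$. On the disc $|s|\le1/4$ it is therefore bounded by $\frac43|s|^{k/2}$ and by $1/3$. Since $1-A+A\log A=O((A-1)^2)$, the functions $\ell_k$ are holomorphic on this disc and bounded uniformly in $k$. By Proposition \ref{product} only those with $k\le6N$ contribute to $l_N$. By Cauchy's estimate they contribute $O(N4^N)$.

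Next, $1/a_k$ vanishes to order $k$ and is bounded by $1$ on the disc. So the coefficient of $s^N$ in $a_k^{1-2j}$ is at most $4^N$ in absolute value, and it is zero unless $k(2j-1)\le N$. As $|B_{2j}|/2j(2j-1)\le(2j-2)!$, the series $\St(1/a_k)$ with $k\ge2$ contribute only to the error term in \eqref{lN}. For $k=1$ the functional equation of the Gamma function gives
\[\St(1/a_1)=\St(s)-(s^{-1}-\tfrac12)\log(1-s)-1 .\]
This proves \eqref{lN}. In particular $l_N=O(w_N)$.

Now we use the recursion $N\gamma_N=\sum_{j=1}^Njl_j\gamma_{N-j}$ and the elementary bounds
\[\sum_{j=1}^{N-1}w_jw_{N-j}=O(w_N/N),\qquad\sum_{j=2}^{N-2}w_jw_{N-j}=O(w_{N-2}).\]
The first bound gives $\gamma_N=O(w_N)$ by induction. The second then gives
\[\gamma_N=l_N+\gamma_1l_{N-1}+O(w_{N-2}).\]
The lemma follows from \eqref{lN} and \eqref{gone}.
\end{proof}

The sum in Lemma \ref{unstable} is at most $(2N+1)2^N$. Hence $|\chi_n|\ge w_n/2$ for large $n$. If $n\equiv2,3\pmod4$, that is $N\equiv3,0\pmod 4$, then $\gamma_N$ is negative and $\chi_n$ is positive. In this case the cohomology of even degree has dimension at least $\chi_n$, and by \eqref{top} it lies in degrees at most $4n+2$. Let $d=4n+2$ in this case, and $d=4n+3$ otherwise. We have shown that
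\[\sum_{i\le d}\dim H^i(K,\cc)\ge\frac{(n-1)!}{2(2\pi)^n}.\]

It remains to pass to absolute cohomology. The algebra $\cc$ acts semisimply on $C^*(K)$, and the projection $K\to\cc$ is an algebraic connection. By Cartan's theorem \cite{Ca}, $H^*(K,\cc)$ is the cohomology of the Cartan model $(S\cc^*\otimes C^*(K))^{\cc}$. Filtering by polynomial degree we obtain a spectral sequence converging to $H^*(K,\cc)$ with
\[E_1=(S\cc^*)^{\cc}\otimes H^*(K).\]
The ring $(S\cc^*)^{\cc}$ is polynomial, on generators of degrees $2$ and $4,8,\dots,4n$. Its dimension in degrees at most $4n+3$ is at most $(2n+2)2^n$. Therefore
\[\sum_{i\le d}\dim H^i(K)\ge\frac{(n-1)!}{(4n+4)(4\pi)^n}.\]
Since $4\pi<13$, the theorem follows.\qed

\section{Basic estimates}

From now on $n$, $k\ge1$ and the cocycle $\omega\in C^k(K)$ are fixed. Let $D_\rho\subset\mathbb C^m$ be the polydisc of radius $\rho$, where $2\le\rho\le7$. Let $\g_\rho$ be the space of bounded holomorphic Hamiltonians on $D_\rho$ that are real at real points, with the supremum norm $\|\cdot\|_\rho$. We write $e^{\tau Y}$ for the flow of the contact vector field $Y$. The letter $C$ denotes constants that depend only on $n$.

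\begin{lem}\label{cauchy}
Let $\rho\ge3$, $0<\delta\le1$ and $\sum\|Y_i\|_\rho\le\e\le\delta^2/C$. Then $u=e^{Y_1}\cdots e^{Y_l}$ is defined on $D_{\rho-\delta}$, where $|u-\id|\le C\e/\delta$. For $Z\in\g_\rho$ one has
\[\|u^*Z-Z\|_{\rho-\delta}\le C\delta^{-2}\e\,\|Z\|_\rho .\]
\end{lem}

\begin{proof}
The components of a contact vector field are first order differential expressions in its Hamiltonian, with polynomial coefficients. By Cauchy's estimate the field of $Y_i$ is bounded by $C\|Y_i\|_\rho/\delta$ on $D_{\rho-\delta/2}$. This gives the first claim. If $u^*\alpha=\lambda\alpha$, then $\log\lambda$ is a sum of integrals of the $\partial_zY_i$ along trajectories, so $|\log\lambda|\le C\e/\delta$. The Hamiltonian of $u^*Z$ is $\lambda^{-1}Z\circ u$, and $|dZ|\le C\|Z\|_\rho/\delta$ on $D_{\rho-\delta/2}$.
\end{proof}

For $\rho\ge3$ and small $\e$, let $G(\rho,\e)$ be the closure, under uniform convergence on $D_2$, of the set of products $e^{Y_1}\cdots e^{Y_l}$ with $\sum\|Y_i\|_\rho\le\e$. By Montel's theorem it is a compact metrizable space, and Lemma \ref{cauchy} holds for all its elements. It decreases as $\rho$ increases, it shrinks to $\{1\}$ as $\e\to0$, and
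\[G(\rho,\e)^{-1}=G(\rho,\e),\qquad G(\rho,\e)\,G(\rho,\e')\subset G(\rho,\e+\e').\]

We may assume that the basis of section 2 contains sets $W_0,\dots,W_{k+1}$ that lie over the unit ball, are convex in one chart, have center $o$, and satisfy $\overline W_{i+1}\subset W_i$. Fix $\e_*$ so small that every element of $G_*=G(3,\e_*)$ defines an arrow $W_j\to W_i$ for all $i<j$. All contactomorphisms below will lie in $G_*$.

Suppose that all the ratios $g_a^{-1}g_b$ of a tuple $(g_0,\dots,g_j)$, $j\le k+1$, lie in $G_*$. Then we denote by $[g_0,\dots,g_j]\in\mathcal N_j$ the simplex with objects $W_0,\dots,W_j$ and arrows $g_{a-1}^{-1}g_a$. A function of tuples is called \emph{invariant} if it depends only on the ratios. We put
\[c(g_0,\dots,g_k)=c[g_0,\dots,g_k].\]
This function is invariant, continuous and bounded, and it is smooth along smooth families. The $W_i$ have the same center and the same convex structure, so \eqref{cocycle} does not depend on which of them are used. Hence $\delta c=0$, where $\delta$ denotes the alternating sum over omitted entries.

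\begin{lem}\label{vanest}
For $X_1,\dots,X_k\in\g$ one has
\[\sum_{\pi\in S_k}\sgn(\pi)\,\partial_{\tau_1}\cdots\partial_{\tau_k}\,c\big(1,e^{\tau_1X_{\pi1}},\dots,e^{\tau_kX_{\pi k}}\big)\Big|_{\tau=0}=\omega(X_1,\dots,X_k).\]
\end{lem}

\begin{proof}
Parametrize iterated cones by cubes. Up to $O(|\tau|^2)$ in the $C^1$ norm, the simplex of the tuple $(1,e^{\tau_1X_1},\dots,e^{\tau_kX_k})$ is the affine simplex with vertices $o$ and $o+\tau_iX_i(o)$. So the integral of $\Omega$ over it is
\[\tau_1\cdots\tau_k\,\omega(X_1,\dots,X_k)/k!+O(|\tau|^{k+1}).\qedhere\]
\end{proof}

\section{Construction of differentiable measures}

A \emph{test function} is a smooth function of a finite jet of $u\in G_*$ at the origin. Test functions separate points, so they are dense among continuous functions. For a contact vector field $X$ put
\[X\varphi(u)=\frac{d}{d\tau}\varphi(e^{\tau X}u)\Big|_{\tau=0}.\]
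On test functions this is the action of the prolongation of $X$.

\begin{dff}
Let $\nu$ be a finite signed measure on $G(\rho,\e)$, where $\e\le\e_*/2$, and let $X\in\g_\rho$. We say that \emph{$X\nu$ exists} if $|\int X\varphi\,d\nu|$ is bounded by a constant times $\sup_{G(\rho,\e)}|\varphi|$ for all test functions $\varphi$. By the Riesz theorem there is then a unique finite signed measure $X\nu$ on $G(\rho,\e)$ with
\begin{equation}\label{parts}
\int X\varphi\,d\nu=\int\varphi\,d(X\nu).
\end{equation}
\end{dff}

The measure $X\nu$ has total mass zero. Whenever the derivatives exist,
\begin{equation}\label{bracket}
X(Y\nu)-Y(X\nu)=-[X,Y]\nu .
\end{equation}
Applying \eqref{parts} to $\varphi(e^{\tau X}u)$ and integrating in $\tau$ we get, for small $\tau$,
\begin{equation}\label{flow}
e^{\tau X}_*\nu-\nu=\int_0^\tau e^{\tau'X}_*(X\nu)\,d\tau' .
\end{equation}
This is an equality of measures, so it may be tested on any bounded Borel function. Dividing it by $\tau$, we see that \eqref{parts} holds for every continuous $\varphi$ whose difference quotients along $X$ converge boundedly. Formula \eqref{flow} also holds for the diagonal action on a product of measures, with the derivative given by the Leibniz rule. To see this, test it on products of test functions.

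\begin{prop}\label{measure}
Let $4\le\rho\le7$ and $0<\e\le\e_*/2$. There are a probability measure $\mu$ on $G(\rho-1,\e)$ and a constant $L$ such that, for all $X\in\g_\rho$, the derivative $X\mu$ exists and has total variation $\|X\mu\|\le L\|X\|_\rho$.
\end{prop}

\begin{proof}
Take a sufficiently small $\e_1>0$ and set
\[\e_{j+1}=\e_j^{3/2},\qquad d_j=\lfloor\e_j^{-1/(16m)}\rfloor,\qquad \delta_j=2^{-j},\qquad\rho_1=\rho,\quad\rho_{j+1}=\rho_j-\delta_j .\]
The number of monomials of degree at most $d_j$ in $x\in\mathbb C^m$ is at most $C\e_j^{-1/16}$. Let $\xi_{j,\mathbf i}$ be independent random variables with a common smooth density supported in $[-1,1]$. Put
\[Y_j=\e_j^{3/4}\sum_{|\mathbf i|\le d_j}\xi_{j,\mathbf i}\,(x/\rho_j)^{\mathbf i},\qquad u_l=e^{Y_1}\cdots e^{Y_l}.\]
Then $\|Y_j\|_{\rho_j}\le C\e_j^{11/16}$. So the $u_l$ lie in $G(\rho-1,\e)$ and converge, uniformly in $\xi$, to a map $u$. Let $\mu$ be the law of $u$.

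By linearity it suffices to treat a field $Z_1$ with $\|Z_1\|_\rho\le\e_1$. Given $Z_j$, let $Z_j^0$ be the Taylor polynomial of degree $d_j$ of its Hamiltonian, and put
\[Z_{j+1}=(e^{Y_j})^*Z_j-\int_0^1(e^{\tau Y_j})^*Z_j^0\,d\tau .\]
Note that $Z_j$ depends only on $Y_1,\dots,Y_{j-1}$. We claim that $\|Z_j\|_{\rho_j}\le\e_j$ for all $j$. Assume this for some $j$. Each homogeneous component of $Z_j$ is then bounded by $\e_j$ on $D_{\rho_j}$. Hence
\[\|Z_j^0\|_{\rho_j}\le(d_j+1)\e_j,\qquad\|Z_j-Z_j^0\|_{\rho_{j+1}}\le C\delta_j^{-1}e^{-d_j\delta_j/7}\e_j .\]
By Lemma \ref{cauchy},
\[\|Z_{j+1}\|_{\rho_{j+1}}\le C\delta_j^{-1}e^{-d_j\delta_j/7}\e_j+C\delta_j^{-2}\e_j^{11/16}\e_j^{15/16}.\]
If $\e_1$ is small, the right side is at most $\e_j^{3/2}$ for every $j$. This proves the claim.

Let $\partial_j$ be the derivative with respect to the variable $Y_j$ in the direction $Z_j^0$. By variation of constants,
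\[\partial_je^{Y_j}=De^{Y_j}\cdot\int_0^1(e^{\tau Y_j})^*Z_j^0\,d\tau .\]
Thus $Z_j\circ e^{Y_j}=\partial_je^{Y_j}+De^{Y_j}\cdot Z_{j+1}$, and by induction
\[Z_1\circ u_l=\sum_{j\le l}\partial_ju_l+Du_l\cdot Z_{l+1}.\]
The last term tends to zero uniformly. So for a test function $\varphi$ we have
\[(Z_1\varphi)(u_l)=\sum_{j\le l}\partial_j\big(\varphi(u_l)\big)+o(1)\qquad(l\to\infty).\]
In the coordinates $\xi_{j,\mathbf i}$ the vector $Z_j^0$ has components bounded by $\e_j^{1/4}$, and they do not depend on these coordinates. Integration by parts shows that the expectation of the $j$-th summand is bounded by $C\e_j^{-1/16}\e_j^{1/4}\sup|\varphi|$. Letting $l\to\infty$ we obtain
\[\Big|\int Z_1\varphi\,d\mu\Big|\le C\sum_j\e_j^{3/16}\cdot\sup_{G(\rho-1,\e)}|\varphi|,\]
and the series converges.
\end{proof}

\begin{cor}\label{second}
\begin{enumerate}
\item In Proposition \ref{measure} one has $\|g_*\mu-\mu\|\le L\e'$ for all $g\in G(\rho,\e')$ and all small $\e'$.
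\item For every small $\e$ there is a probability measure $\nu$ on $G(4,\e)$ such that $Y\nu$ and $X(Y\nu)$ exist for all $X,Y\in\g$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) For $g=e^Y$ use \eqref{flow}. For products use the triangle inequality, and for limits the weak lower semicontinuity of total variation.

(2) Let $\mu_1$ on $G(6,\e/2)$ and $\mu_2$ on $G(4,\e/2)$ be given by Proposition \ref{measure}, and let $\nu=\mu_1*\mu_2$. Then $Y\nu=(Y\mu_1)*\mu_2$ by \eqref{parts}. Put $\varphi_v(u)=\varphi(vu)$. Since $e^{\tau X}v=ve^{\tau v^*X}$, we have
\[\int X\varphi\,d(Y\nu)=\int\Big(\int(v^*X)\varphi_v\,d\mu_2\Big)\,d(Y\mu_1)(v).\]
By Lemma \ref{cauchy} the norm $\|v^*X\|_5$ is bounded for $v\in G(6,\e/2)$. Hence the inner integral is bounded by a constant times $\sup_{G(4,\e)}|\varphi|$.
\end{proof}

\section{Subdividing measurable cochains}

We use three standard facts about standard Borel spaces (\cite{Ke}, 18.1, 18.18 and 21.10). A Borel set in a product has a universally measurable section over its projection. If its fibers are compact, the section can be taken Borel. Compositions of universally measurable maps are universally measurable.

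\begin{lem}\label{primitive}
Suppose that $H_j(\BG;\Q)$ is countable for $j<k$, and that $c$ takes countably many values on $k$-cycles. Then $c=\delta b+c'$ on $\mathcal N_k$, where $b$ and $c'$ are universally measurable and $c'$ takes countably many values.
\end{lem}

\begin{proof}
Each $C_j=\Q[\mathcal N_j]$ is a standard Borel space, on which addition and the boundary operator are Borel. For $j<k$ choose a countable subspace $R_j$ of the space of $j$-cycles that maps isomorphically onto the homology. There is a universally measurable map $\Sigma_j$ from $j$-cycles to $C_{j+1}$ with $z-\partial\Sigma_j(z)\in R_j$.

Put $h_{-1}=0$, and define linear maps inductively on simplices by
\[z_j(\sigma)=\sigma-h_{j-1}\partial\sigma\quad(j\le k),\qquad h_j(\sigma)=\Sigma_j(z_j(\sigma))\quad(j<k).\]
We have to check that $z_j(\sigma)$ is a cycle. By induction $y-h_{j-2}\partial y-\partial h_{j-1}y\in R_{j-1}$ for all $y\in C_{j-1}$. For $y=\partial\sigma$ this says that $\partial z_j(\sigma)\in R_{j-1}$, and the only boundary in $R_{j-1}$ is zero. Now take $b=c\circ h_{k-1}$ and $c'=c\circ z_k$.
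\end{proof}

The function $b$ need not be integrable. We remove this defect, and the term $c'$ with it, by a barycentric subdivision whose barycenters are chosen in a set where $b$ and $c'$ behave well.

\begin{prop}\label{bounded}
Let $c=\delta b+c'$ as in Lemma \ref{primitive}. Then there are $\e>0$ and a bounded invariant Borel function $\beta$ on $G(4,\e)^k$ such that $c=\delta\beta$ on $G(4,\e)^{k+1}$.
\end{prop}

\begin{proof}
Let $\mu$ be a measure on $S=G(3,\e_*/10)$ given by Proposition \ref{measure} with $\rho=4$. Put $\eta=1/(2(k+1)!)$. For $\Lambda\subset S^j$ and $x\in S^{j-1}$ write $\Lambda(x)=\{y:(x,y)\in\Lambda\}$.

\emph{Step 1.} There are compact sets $\Lambda_j\subset S^j$, $0\le j\le k$, and $O_j\subset S$, $1\le j\le k$, all of positive measure, such that:
\begin{enumerate}
\item $c'[1,x]$ is constant for $x\in\Lambda_k$;
\item $b[1,x]$ is continuous on $\Lambda_{k-1}$;
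\item $\mu(O_j\setminus\Lambda_j(x))<\eta\,\mu(O_j)$ for all $x\in\Lambda_{j-1}$.
\end{enumerate}
Here $S^0$ is a point. The set $\Lambda_k$ exists because $c'$ takes countably many values. Suppose that $\Lambda_j$ is chosen. The map that sends $x$ to the indicator function of $\Lambda_j(x)$ is measurable with values in the separable space $L^1(\mu)$, and it is nonzero on a set of positive measure. Cover its nonzero values $f$ by countably many of the open balls with center $f$ and radius $\eta\|f\|$. One of these balls has a preimage of positive measure. Its center is the indicator function of some $\Lambda_j(x_0)$, which we take as $O_j$. Let $\Lambda_{j-1}$ be a compact subset of the preimage that has positive measure. For $j=k$ we arrange (2) by Lusin's theorem.

\emph{Step 2.} The compact sets $O_j^+=G(4,2\e)\,O_j$ decrease to $O_j$ as $\e\to0$. Fix $\e<\e_*/10$ such that
\[\mu(O_j^+\setminus O_j)+2L\e<\eta\,\mu(O_j)\quad\text{for all }j .\]
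Let $g\in G(4,2\e)$ and $x\in\Lambda_{j-1}$. By (3) and Corollary \ref{second}(1),
\begin{equation}\label{bad}
\mu\{y\in O_j: gy\notin\Lambda_j(x)\}\le g_*\mu\big(O_j^+\setminus\Lambda_j(x)\big)<\frac{\mu(O_j)}{(k+1)!}.
\end{equation}

\emph{Step 3.} Consider tuples $\sigma=(g_0,\dots,g_j)$, $j\le k$, with all ratios in $G(4,2\e)$. We assign to each of them a \emph{barycenter} $v(\sigma)$. For $j=0$ it is $g_0$. For $j>0$ it will be $g_0\,y(\sigma)$, where $y(\sigma)\in O_j$ is an invariant Borel function of $\sigma$. We require that
\begin{equation}\label{good}
\big(g_a^{-1}v(\sigma_1),\dots,g_a^{-1}v(\sigma_j)\big)\in\Lambda_j
\end{equation}
for every complete flag of faces $(g_a)=\sigma_0\subset\sigma_1\subset\dots\subset\sigma_j=\sigma$.

Suppose this has been done in dimensions below $j$. Each of the $(j+1)!$ flags imposes a condition $g_a^{-1}g_0\,y\in\Lambda_j(x)$, where $x\in\Lambda_{j-1}$ is an invariant Borel function of $\sigma$. By \eqref{bad} some $y\in O_j$ satisfies all these conditions. The set of such $y$ is compact, so a Borel choice exists.

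\emph{Step 4.} Define the barycentric subdivision by $\sd(g)=(g)$ and
\[\sd\sigma=(-1)^j(\sd\partial\sigma,\,v(\sigma)).\]
Thus $\sd\sigma$ is a signed sum over the flags, and for $j>0$ the signs add up to zero. The faces that do not omit the last entry cancel in pairs, and two cancelling faces use the same objects $W_i$. So $\partial[\sd\sigma]=[\sd\partial\sigma]$ in the nerve.

Let $\sigma$ have dimension $k$. By \eqref{good} and (1) we have $c'[\sd\sigma]=0$. Therefore
\[c(\sd\sigma)=b[\sd\partial\sigma].\]
Let $h$ be the standard chain homotopy with $\partial h+h\partial=\sd-\id$. In each dimension $h\sigma$ is a fixed integer combination of tuples of barycenters of faces of $\sigma$. Their ratios lie in $G_*$. Since $\delta c=0$, we have $c(\sd\sigma)-c(\sigma)=c(h\partial\sigma)$. For tuples $\sigma'$ of dimension $k-1$ put
\[\beta(\sigma')=b[\sd\sigma']-c(h\sigma').\]
Then $\delta\beta=c$. The function $\beta$ is invariant. It is bounded and Borel by \eqref{good} and (2).
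\end{proof}

\section{Proofs of Theorems \ref{real} and \ref{main}}

\begin{proof}[Proof of Theorem \ref{real}]
Suppose that the class of $c$ takes countably many values. We have to show that $\omega(\zeta)=0$ for every cycle $\zeta\in\Lambda^k\g$.

Let $\e$ and $\beta$ be given by Lemma \ref{primitive} and Proposition \ref{bounded}. For $\e'\le\e/2$ let $\nu$ be a measure on $G(4,\e')$ as in Corollary \ref{second}(2). Define a linear map from $\Lambda^j\g$ to signed measures on $G(4,\e')^{j+1}$ by
\[\Theta(X_1\wedge\dots\wedge X_j)=\sum_{\pi\in S_j}\sgn(\pi)\;\nu\otimes X_{\pi1}\nu\otimes\dots\otimes X_{\pi j}\nu .\]

The measures $X\nu$ have total mass zero. So only the face of $\delta\beta$ that omits the entry $g_0$ contributes to the integral against $\Theta$, and
\begin{equation}\label{face}
\int c\;d\Theta(X_1\wedge\dots\wedge X_k)=\sum_\pi\sgn(\pi)\int\beta\;d(X_{\pi1}\nu\otimes\dots\otimes X_{\pi k}\nu).
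\end{equation}
Apply \eqref{flow} to the diagonal action of $e^{\tau X_1}$ on $\kappa=\nu\otimes X_2\nu\otimes\dots\otimes X_k\nu$, and integrate $\beta$. As $\beta$ is invariant, the left side gives zero and the right side gives $\tau\int\beta\,d(X_1\kappa)$. By the Leibniz rule this means that
\begin{multline*}
\int\beta\;d(X_1\nu\otimes\dots\otimes X_k\nu)\\
=-\sum_{i=2}^k\int\beta\;d\big(\nu\otimes X_2\nu\otimes\dots\otimes X_1(X_i\nu)\otimes\dots\otimes X_k\nu\big).
\end{multline*}
Insert this in \eqref{face}, and combine the two permutations that differ by exchanging the positions $1$ and $i$. By \eqref{bracket} the right side of \eqref{face} becomes
\[\sum_{a<b}(-1)^{a+b-1}\int\beta\;d\Theta\big([X_a,X_b]\wedge X_1\wedge\dots\widehat{X_a}\dots\widehat{X_b}\dots\wedge X_k\big).\]
Up to an overall sign, the chain occurring here is the boundary of $X_1\wedge\dots\wedge X_k$. Hence
\begin{equation}\label{zero}
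\int c\;d\Theta(\zeta)=0 .
\end{equation}

On the other hand, $c$ is smooth along flows, so we may use \eqref{parts} in each variable. It shows that $\int c\,d\Theta(X_1\wedge\dots\wedge X_k)$ is the $\nu^{k+1}$-average of the function
\[(u_0,\dots,u_k)\mapsto\sum_\pi\sgn(\pi)\,\partial_{\tau_1}\cdots\partial_{\tau_k}\,c\big(u_0,e^{\tau_1X_{\pi1}}u_1,\dots,e^{\tau_kX_{\pi k}}u_k\big)\Big|_{\tau=0}.\]
This function is continuous and does not depend on $\nu$. By Lemma \ref{vanest} its value at $(1,\dots,1)$ is $\omega(X_1,\dots,X_k)$. Letting $\e'\to0$ in \eqref{zero} we obtain $\omega(\zeta)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{lie} there is $k$, with $1\le k\le4n+2$, such that $H^k(K)\ne0$. By Theorem \ref{real} the groups $H_j(\BG;\Q)$, $j\le k$, cannot all be countable. Let $i\le k$ be the first degree in which this homology is uncountable. The space $\BG$ is $(2n+2)$-connected \cite{Na}, so $i\ge2n+3$.

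Call an abelian group $A$ \emph{small} if $A\otimes\Q$ is countable. Small groups form a Serre class. By the Hurewicz theorem modulo this class, $\pi_j(\BG)$ is small for $j<i$, and $\pi_i(\BG)$ is not small.
\end{proof}

\section{Proof of Corollary \ref{groups}}

Let $i$ be as in the last proof and $q=i-m$, so that $2\le q\le2n+1$. Put $H=\cont_c(M,\alpha)_0$, and let $B\overline H$ be the homotopy fiber of $BH^\delta\to BH$, where $H^\delta$ is the discrete group. Nariman's theorem \cite{Na} states that $B\overline H$ has the homology of the space $\mathcal S$ of compactly supported sections of a bundle over $M$ with fiber $\BG$, associated with the contact structure.

The space $\mathcal S$ is simply connected, because the fiber is $(m+1)$-connected. Obstruction theory gives a spectral sequence
\[E_2^{a,b}=H_c^a(M;\pi_b\BG)\Longrightarrow\pi_{b-a}\mathcal S .\]
The coefficients are constant, since $U(n)$ is connected. All terms with $b<i$ are small. The term $E_2^{m,i}=\pi_i(\BG)$ is not small. It emits no differentials, and it receives them only from terms with $b<i$. So $\pi_j\mathcal S$ is small for $j<q$ and not small for $j=q$. By the Hurewicz theorem the same holds for $H_j(B\overline H)$.

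The homotopy groups of $H$ are countable, because the space of smooth maps $S^j\to H$ is separable and nearby maps are homotopic. Hence the simply connected space $BH$ has countable homology. In the Serre spectral sequence of $B\overline H\to BH^\delta\to BH$ the term $E^2_{0,q}=H_q(B\overline H)$ therefore receives differentials only from small groups. Thus $H_q(BH^\delta;\Q)$ is uncountable.\qed

\section{Final remarks}

Proposition \ref{product} gives
\[\log\gamma=2s+2s^2+\tfrac53s^3+3s^4+\cdots,\qquad\gamma=1+2s+4s^2+7s^3+13s^4+\cdots .\]
By Lemma \ref{unstable}, the values of $\chi_n$ for $n=0,1,2,3$ are $2,6,14,27$. The truncated Weil algebra would give the number of independent invariant polynomials on $\cc$ of degree at most $2n+1$. This number is $\sum_{j\le n}(2n+2-2j)\ptn(j)$, with values $2,6,14,28$. So the two first differ in codimension $7$.

For $n\equiv0,1\pmod4$ the Euler characteristic is eventually negative, and it does not exclude that all the new classes have degree $4n+3$. Theorems \ref{lie} and \ref{real} still give the following alternative.

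\begin{cor}
For every sufficiently large $n$, either $H_i(\BG;\Q)$ is uncountable for some $i\le4n+2$, or $H^{4n+3}(K_n)$ has dimension at least $n!/13^n-1$ and each of its nonzero elements takes uncountably many values on $H_{4n+3}(\BG;\Q)$.
\end{cor}

We have not computed the least $n$ to which Theorem \ref{main} applies. The proof also does not determine the degree $i$. In particular, it does not exhibit a specific nontrivial characteristic class, since uncountable homology might already occur below the first nonzero group $H^k(K)$, $k>0$.

Apart from the shift in $a_1$, the divergent terms $\St(1/a_k)$ in Proposition \ref{product} are those in Borinsky's formula \cite{Bo} for the odd commutative graph complex of Kontsevich \cite{Ko}. This suggests that the new classes come from graph cohomology, and that the connectivity of $\BG$ is related to the degrees in which graph cohomology occurs. It would be interesting to construct contact foliations on which such classes can be evaluated.

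\end{document}
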